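# Non-uniqueness of free-energy solutions to the three-dimensional drift–diffusion equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that weak solutions satisfying the free energy inequality are not unique for the drift–diffusion (Poisson–Nernst–Planck) equations in three dimensions. The result holds for the classical two-species system and for the three-species memristor model, whenever the ions are sufficiently slower than the electrons. The coefficients are constant and there is no forcing or doping. For two species we obtain a continuum of solutions with the same positive datum in $L^{3/2,\infty}$. All of them are smooth for $t>0$ and satisfy the free energy equality. This is sharp, since uniqueness holds for every datum in $L^{3/2}$.

## 1. Introduction

### 1.1 Results

We study

$$
\partial_tc_i=D_i\operatorname{div}(\nabla c_i+z_ic_i\nabla V),\qquad -\Delta V=\sum_i z_ic_i \tag{1}
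$$

in two settings.

**(B) The bipolar system.** Here $\Omega=\mathbb T^3$, $c=(N,Q)$, $z=(-1,1)$ and $D=(1,\varepsilon)$. The data have zero total charge. We put $c^*=(N^*,Q^*)=(1,1)$.

**(M) The memristor model.** Here $\Omega\subset\mathbb R^3$ is a bounded Lipschitz domain with $\partial\Omega=\Gamma_D\cup\Gamma_N$, where $\Gamma_D$ has positive measure and $\Gamma_N$ is relatively open. The densities $c=(N,P,Q)$ of electrons, holes and oxygen vacancies have $z=(-1,1,1)$ and $D=(1,1,\varepsilon)$. Fix a positive constant state $c^*=(N^*,P^*,Q^*)$ with $N^*=P^*+Q^*$. We impose $(N,P,V)=(N^*,P^*,0)$ on $\Gamma_D$, no-flux conditions for $N,P,V$ on $\Gamma_N$, and a no-flux condition for $Q$ on all of $\partial\Omega$. Up to the unit of time, this is the model of Jourdana, Jüngel and Zamponi [15] for an undoped, unbiased device. Its physical regime is $\varepsilon\ll1$.

With $H(u|\bar u)=u\log(u/\bar u)-u+\bar u$, define

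$$
\mathcal F=\sum_i\int H(c_i|c_i^*)+\frac12\int|\nabla V|^2,\qquad
\xi_i=2\nabla\sqrt{c_i}+z_i\sqrt{c_i}\,\nabla V,\qquad
\mathcal D=\sum_iD_i\int|\xi_i|^2 .
$$

**Definition.** An *energy solution* with datum $0\le c^{\rm in}\in L^{6/5}(\Omega)$ is a nonnegative, weakly continuous map $c:[0,\infty)\to L^1(\Omega)$ with $c(0)=c^{\rm in}$ and the following properties.

- $V(t)\in H^1$ solves the Poisson problem weakly, with bounded test functions.
- $\sqrt{c_i}\in L^2_{\rm loc}([0,\infty);W^{1,1})$, with the prescribed Dirichlet traces.
- $\partial_tc_i=D_i\operatorname{div}(\sqrt{c_i}\,\xi_i)$ holds weakly, including the no-flux conditions.
- $\mathcal F(t)+\frac12\int_0^t\mathcal D\le\mathcal F(0)$ for all $t$.

This is the solution class of [15]. The factor $\frac12$ is there only to match that paper.

**Theorem 1 (non-uniqueness).** *In each of the settings (B) and (M), place the origin at any point of $\Omega$. There are $\varepsilon_0>0$ and a datum $c^{\rm in}$, smooth away from the origin and satisfying*

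$$
c_i^*\le c_i^{\rm in}(x)\le C|x|^{-2},
$$

*with the following property. For every $0<\varepsilon\le\varepsilon_0$, there are two energy solutions with datum $c^{\rm in}$ that do not agree on any interval $(0,\tau)$. In setting (B) there is a continuum of energy solutions with this datum.*

For two species, the next theorem shows that these solutions are classical for positive times and that the singularity of the datum is optimal.

**Theorem 2.** *Consider setting (B) with any $\varepsilon>0$.*

*(a) Every energy solution is smooth for $t>0$, belongs to $C([0,\infty);L^1)$, and satisfies $\mathcal F(t)+\int_0^t\mathcal D=\mathcal F(0)$.*

*(b) If $c^{\rm in}\in L^{3/2,\infty}$, then $c\in L^\infty(0,\infty;L^{3/2,\infty})\cap C([0,\infty);L^p)$ for all $p<3/2$, and $\|c(t)\|_\infty\le C/t$ for $t\le1$.*

*(c) If $c^{\rm in}\in L^{3/2}$, the energy solution is unique.*

Theorem 1 is the main result. Theorem 2 follows by standard methods.

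### 1.2 Previous results

Global existence and uniqueness for two species with regular data go back to Mock [22] and Gajewski–Gröger [8]. Kurokiba and Ogawa [19] proved well-posedness in $L^p$ above the scaling-critical exponent, and Karch [18] treated small critical data. Iwabuchi and Ogawa [13] showed that the solution map is discontinuous in certain Besov spaces of negative order. That result does not give two solutions with one datum.

For more species in three dimensions, the general large-data theory is a theory of free-energy weak solutions. Existence was proved by Bothe, Fischer, Pierre and Rolland [5], and for memristors in [15]. Jüngel, Sun and Xhahysa [17] proved that a Scharfetter–Gummel scheme converges to a weak solution along a subsequence. Uniqueness of weak solutions is known under additional regularity assumptions; see [12], the weak–strong result for the reduced model in [15], and the review [16]. To my knowledge, non-uniqueness of energy solutions was not known for any system of the form (1).

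For the attractive Keller–Segel system, Luongo and Pappalettera [21] derived non-uniqueness from a spectral instability. The corresponding Navier–Stokes question is the uniqueness of Leray–Hopf solutions; see [14, 1, 10, 11].

Theorem 1 shows that the free energy inequality does not select a solution. Hence compactness proofs of convergence, such as that of [17], cannot in general be completed by a uniqueness argument. In (B), the classical solution map has no continuous extension to $L^p$ for any $p<3/2$.

The ratio $\varepsilon_0$ is obtained by compactness and is not explicit. I do not decide the case $\varepsilon=1$, which is the normalization used in [17]. Nor do I decide whether solutions of (M) with bounded data stay bounded.

### 1.3 The mechanism

The datum consists of infinitely many scaled copies of one device, accumulating at the origin. We call the copies *stages*. In each stage the slow ions create an almost static field. By Runge's theorem, this field can approximate the gradient of any subharmonic function on a comb-shaped set.

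The electrons of a stage start as a fine grating that drifts toward the comb. The teeth of the comb lead alternately to two resting places. The dipole field of the next smaller stage, which has already come to rest, shifts the grating by a quarter period up or down. This shift decides where all the electrons end up. Thus one bit passes from each stage to the next larger one. The times involved are summable, so the bit can be inserted at infinitely small scale, where it leaves no trace in the datum.

The idea that information can reach large scales from arbitrarily small ones in finite time goes back to Lorenz [20]. Cascade constructions of non-uniqueness for fluids appear in [6, 11], and the idea of building logic gates inside an evolution equation is due to Tao [23]. No results from these papers are used.

## 2. Energy solutions

**Lemma 3.** *If $c^{{\rm in},k}\to c^{\rm in}$ in $L^{6/5}$, any corresponding energy solutions have a subsequence that converges, weakly in $L^1$ for each $t$, to an energy solution with datum $c^{\rm in}$. Every admissible datum in $L^{6/5}$ has an energy solution.*

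*Proof.* The initial free energies converge. So the densities are equi-integrable, $\nabla V^k$ is bounded in $L^\infty L^2$, and $\xi_i^k$ is bounded in $L^2L^2$. The fluxes are bounded in $L^2L^1$, which gives weak equicontinuity in time.

The identity $2\nabla\sqrt{c_i}=\xi_i-z_i\sqrt{c_i}\nabla V$ bounds $\min(c_i^k,\lambda)$ in $L^2_{\rm loc}W^{1,1}$ for each $\lambda$. Together with equi-integrability, this shows that spatial mollifications approximate $c^k$ in $L^1_{\rm loc}$ uniformly in $k$. The mollifications are compact by Arzelà–Ascoli. Hence, along a subsequence, $\sqrt{c_i^k}$ converges strongly in $L^2$ on finite time intervals. The fluxes and $\nabla\sqrt{c_i^k}$ then converge weakly in $L^1$. The equations and traces pass to the limit, and the energy inequality follows by lower semicontinuity. The same argument applies to solutions on intervals $[0,T_k]$ with $T_k\to\infty$.

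It remains to have existence for a dense set of data. In (M), Theorem 1 of [15] gives energy solutions on any finite interval for $L^2$ data. Our boundary data are in thermal equilibrium, so the energy inequality there has no remainder. In (B), smooth positive data have global smooth solutions, because $\max(\|N\|_\infty,\|Q\|_\infty)$ is nonincreasing by the maximum principle. ∎

*Proof of Theorem 2.* (a) Test the Poisson equation with $\min(Q,\lambda)-\min(N,\lambda)$, which has the sign of $Q-N$. This gives

$$
\sum_i\int_{\{c_i<\lambda\}}\big(z_i\sqrt{c_i}\,\xi_i\cdot\nabla V-c_i|\nabla V|^2\big)\ge0 .
$$

Hence $\sqrt{c_i}\nabla V$ and $\nabla\sqrt{c_i}$ lie in $L^2L^2$.

Let $\beta\in C^2$ be convex with $\beta''$ compactly supported, and put $G(u)=u\beta'(u)-\beta(u)$. Then

$$
\frac d{dt}\sum_i\frac1{D_i}\int\beta(c_i)+\sum_i\int\beta''(c_i)|\nabla c_i|^2=-\int(G(N)-G(Q))(N-Q)\le0 \tag{2}
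$$

holds in integrated form between any two times $t_2>t_1\ge0$. To justify this, mollify in space. By Cauchy–Schwarz, the product of the mollified flux and the mollified gradient is at most

$$
2(c_i)_\delta\,\big((|\xi_i|^2)_\delta\,(|\nabla\sqrt{c_i}|^2)_\delta\big)^{1/2}.
$$

Since $u\beta''(u)$ is bounded, dominated convergence applies. By approximation, the inequality extends to $\beta=(u-\lambda)_+^2$, and, without the gradient term, to $\beta=(u-\lambda)_+$.

For almost every $t_0$ we have $c(t_0)\in L^3$. After such a time, (2) gives $c\in L^\infty L^2$ and $\nabla c\in L^2L^2$. The drift is then in $L^\infty L^6$. The local boundedness theorem [4] and parabolic bootstrapping give smoothness.

The energy equality therefore holds between positive times. Lower semicontinuity and the energy inequality give $\mathcal F(t)\to\mathcal F(0)$ as $t\to0$, so the equality holds from $t=0$. Strict convexity of the entropy then gives $c(t)\to c^{\rm in}$ in $L^1$.

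(b) The quantity $\sup_\lambda\lambda^{1/2}\int(u-\lambda)_+$ is comparable to $\|u\|_{3/2,\infty}^{3/2}$. So (2) gives, for every $\lambda\ge0$,

$$
\|(c(t)-\lambda)_+\|_{3/2,\infty}\le C\delta_\lambda,\qquad \delta_\lambda:=\|(c^{\rm in}-\lambda)_+\|_{3/2,\infty}.
$$

With (a), this proves the first assertion.

Now use $\|u\|_2^6\le C\|u\|_{3/2,\infty}^4\|u\|_{H^1}^2$. By (2), the function $Y=\sum D_i^{-1}\|(c_i-\lambda)_+\|_2^2$ satisfies $Y'\le CY-C^{-1}\delta_\lambda^{-4}Y^3$. Thus

$$
\|(c(t)-\lambda)_+\|_2\le C\delta_\lambda t^{-1/4}\qquad(t\le1). \tag{3}
$$

In particular $\|c(t)\|_2+\|\nabla V(t)\|_6\le Ct^{-1/4}$. These bounds are scale invariant, so local boundedness on cylinders of radius comparable to $\sqrt t$ gives $\|c(t)\|_\infty\le C/t$.

(c) Here $\delta_\lambda\to0$ as $\lambda\to\infty$, so (3) gives $t^{1/4}\|c(t)\|_2\to0$ as $t\to0$. Let $c,c'$ be two solutions and put $d(\tau)=\sup_{t\le\tau}t^{1/4}\|c-c'\|_2$. Use Duhamel's formula with

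$$
\|e^{t\Delta}\operatorname{div}f\|_2\le Ct^{-3/4}\|f\|_{3/2},\qquad\|\nabla V\|_6\le C\|c\|_2 .
$$

This yields $d(\tau)\le o(1)\,d(\tau)$ as $\tau\to0$. The solutions agree for a short time, and afterwards by uniqueness of smooth solutions. ∎

## 3. Construction of the stages

### 3.1 Notation

Let $K(x)=x/(4\pi|x|^3)$ and $E[f]=K*f$, so that $\operatorname{div}E[f]=f$. The parameters will be chosen in the order

$$
\Lambda\text{ large},\quad M\text{ large},\quad\kappa\text{ small},\quad A\text{ large},\quad\theta\text{ small},\quad\varepsilon\text{ small}.
$$

In Sections 3 and 4, constants without subscripts are absolute. A subscript indicates dependence on that parameter and the earlier ones. The symbol $o(1)$ refers to $\kappa\to0$ with $\Lambda$ and $M$ fixed, uniformly in everything else.

For $j\in\mathbb Z$ put

$$
\ell_j=\Lambda^{-j},\qquad (S_jf)(x)=\ell_j^{-2}f(x/\ell_j),\qquad x_*=\Lambda\frac{e_1+e_3}{\sqrt2},\qquad y=x-x_* .
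$$

Functions of $y$ are regarded as functions of $x$. Stage $j$ occupies the ball $U_j=\ell_j\{x:|y|<15\}$. For $\Lambda\ge100$,

$$
\operatorname{dist}(\{|y|\le30\},U_j)\ge\tfrac12\Lambda\max(1,\ell_j)\qquad(j\ne0). \tag{4}
$$

Set $\gamma=1/100$ and fix the following smooth functions.

- A function $a(y)\ge0$ of integral one, even in $y_2$ and in $y_3$, compactly supported in $(-3-\gamma,-3)\times(-1,1)^2$.
- A $4$-periodic function $\omega\ge0$ of mean one, supported in $4\mathbb Z+[-\gamma,\gamma]$.
- For $\sigma=\pm1$, a convex function $f_\sigma$ with $f_\sigma(r)=-r$ for $r\le-3/2$ and $f_\sigma'(r)=r-\sigma$ near $r=\sigma$.
- A radially nonincreasing function $\zeta(y)$, equal to $1$ for $|y|\le14$ and to $0$ for $|y|\ge15$.

Choose $T_0$ so that every solution of $\dot r=-f_\sigma'(r)$ starting in $[-4,-3]$ satisfies $|r(t)-\sigma|\le\gamma/4$ for $t\ge T_0$. Put

$$
T=2\Lambda^2>T_0,\qquad s=\frac{3}{8\pi\Lambda^5},\qquad h=\kappa s .
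$$

For an electron density $N$, define the rescaled density and the barycentre of stage $j$ by

$$
N^{(j)}(x,t)=\ell_j^2N(\ell_jx,\ell_j^2t),\qquad X_j(t)=\kappa^{-1}\int y\,\zeta(y)\,N^{(j)}(x,t)\,dx .
$$

We say that **stage $j$ is in state $\sigma$** if $|X_j(t)-\sigma e_1|\le\gamma$ for all $t\in[T_0,T]$.

### 3.2 The electrons

Let $k\in\{0,1,\dots,\infty\}$. If there are $k$ smaller stages, the predicted electron field in stage $0$, divided by $\kappa$, is

$$
F^k(y,t)=E[a](y-te_1)+\sum_{j<0}E[S_ja](x)+\sum_{j=1}^k\ell_jK(x-\ell_jx_*).
$$

It omits the dipole moments of the smaller stages. By (4), the series converge with all derivatives on $|y|\le5$.

Put $\tau(y)=-2-y_1$, which lies in $[1,1+\gamma]$ on $\operatorname{supp}a$. Given $\sigma=\pm1$, define

$$
Z^k(y)=\int_0^{\tau(y)}F_3^k(y+te_1,t)\,dt-\sigma s\,\mathbf 1_{\{k=0\}},\qquad
n^k(y)=\kappa\,\nu_k\,a(y)\,\omega\Big(\frac{y_3+\kappa Z^k(y)}h\Big). \tag{5}
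$$

The constant $\nu_k=1+o(1)$ is chosen so that $\int n^k=\kappa$. Then $0\le n^k\le C\kappa$, and $n^k/\kappa\rightharpoonup a$ as $\kappa\to0$, uniformly in $k$. For fixed $\kappa$, we have $n^k\to n^\infty$ in $C^\infty$ as $k\to\infty$.

Only $n^0$ depends on $\sigma$. Set

$$
N_0^{k,\sigma}=\sum_{j\le k}S_jn^{k-j}\quad(k<\infty),\qquad N_0^{\infty,\sigma}=\sum_{j\in\mathbb Z}S_jn^\infty .
$$

The last function does not depend on $\sigma$.

### 3.3 The ions

In the $y$ coordinates, let the *comb* $\mathcal C$ be the union of the box $[-4,-2]\times[-2,2]^2$ and the teeth

$$
[-2,2]^2\times\big[(m-\tfrac34)h,(m+\tfrac34)h\big],\qquad m\text{ odd},\quad|m|h\le\tfrac32 .
$$

Tooth $m$ has *type* $\sigma(m)\in\{\pm1\}$, where $\sigma(m)\equiv m\pmod 4$. The comb lies in $\{|y|<5\}$. Its complement is connected, since every point outside it can be moved to infinity parallel to $e_2$.

For $M\ge6$, choose a smooth convex function $g\ge0$ with $g(r)=0$ for $r\le-2+1/M$ and $g(r)\ge M$ for $r\ge-2+2/M$. Define $\Psi=-y_1$ near the box, and

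$$
\Psi=f_{\sigma(m)}(y_1)+\tfrac12g(y_1)(y_3-mh)^2\quad\text{near tooth }m .
$$

Then $\Psi$ is smooth on a neighbourhood of $\mathcal C$. Convexity of $f_\sigma$ and $g$ gives $0\le\Delta\Psi\le C_M$ there.

The next lemma realizes this potential by positive charges, taking all the other stages into account.

**Lemma 4.** *Let $\Lambda$ exceed an absolute constant. For all sufficiently large $A$ there is $0\le q\in C_c^\infty(\{|y|<8\})$ such that $Q_0=\sum_{j\in\mathbb Z}S_jq$ and $b=-E[Q_0]$ satisfy*

$$
q=\Delta\Psi,\qquad|b+\nabla\Psi|\le\kappa^2\qquad\text{on }\mathcal C, \tag{6}
$$

$$
|b|\le A,\qquad b\cdot y\le-A/C\qquad\text{for }9\le|y|\le20. \tag{7}
$$

*Proof.* Multiply $\Delta\Psi$ by a cutoff to obtain $0\le q_1\in C_c^\infty(\{|y|<5\})$ equal to $\Delta\Psi$ near $\mathcal C$. Then $\Psi-\Delta^{-1}q_1$ is harmonic near $\mathcal C$.

The Runge–Walsh theorem [3, §2.6] states that a function harmonic near a compact set with connected complement is a uniform limit there of harmonic polynomials. Apply it on a slightly larger comb. We obtain a harmonic polynomial $\Pi$ with

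$$
|\nabla\Psi-E[q_1]-\nabla\Pi|\le\kappa^2\quad\text{on }\mathcal C .
$$

Fix a smooth radial function $\alpha(|y|)\ge0$ of integral one, supported in $6\le|y|\le7$. If $u_l$ is a homogeneous harmonic polynomial of degree $l$, the expansion of the Newtonian kernel gives

$$
E[\alpha\,u_l(y/|y|)]=-d_l\nabla u_l\ \text{ for }|y|<6,\qquad d_l=\frac1{2l+1}\int_6^7\alpha(r)r^{1-l}dr\ge\frac{7^{-l}}{C(2l+1)} .
$$

Let $u=\sum u_l$ be harmonic with bounded gradient in $|y|<20$. For $l\ge1$ we have $\sup_{S^2}|u_l|\le C(2l+1)20^{-l}\|\nabla u\|_\infty$. Hence $\mathcal B(\nabla u):=-\sum_{l\ge1}u_l/d_l$ is a smooth function on $S^2$, and

$$
\|\mathcal B(\nabla u)\|_\infty\le C\|\nabla u\|_\infty,\qquad E[\alpha\,\mathcal B(\nabla u)]=\nabla u\ \text{ for }|y|<6 .
$$

For $f$ supported in $|y|<8$, put $\mathcal R[f]=\sum_{j\ne0}E[S_jf]$. On $|y|<20$ this is the gradient of a harmonic function, and (4) bounds it by $C\Lambda^{-3}\|f\|_1$. For large $\Lambda$, the equation

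$$
\psi=\mathcal B\big(\nabla\Pi-\mathcal R[q_1+\alpha(A+\psi)]\big)
$$

can therefore be solved by contraction in $C(S^2)$. The solution is smooth, and $\|\psi\|_\infty\le C_\kappa+CA\Lambda^{-3}$.

For large $A$, the function $q=q_1+\alpha(A+\psi)$ is nonnegative. The uniform shell $A\alpha$ has zero field inside, so $E[Q_0]=E[q_1]+\nabla\Pi$ for $|y|<6$. This proves (6). For $9\le|y|\le20$ we have $b=-AK(y)+O(C_\kappa+A\Lambda^{-3})$, which proves (7). ∎

## 4. The problem with frozen ions

Let $0\le\theta\le1$ and $Q_\theta=Q_0+\theta|x|^{-2}$. Write $B_L=\{|x|<L\}$.

A *frozen solution* at temperature $\theta$, with constant $C_0$, is a family $N(t)$, $0\le t\le T$, of nonnegative Radon measures on $\mathbb R^3$ with the following three properties.

First, $N(0)=N_0^{k,\sigma}+\theta|x|^{-2}$ for some $k$ and $\sigma$.

Second, for $L\ge1$ and $\varphi\in C_c^\infty(B_L)$,

$$
N(t)(B_L)\le C_0L,\qquad\Big|\int\varphi\,d(N(t)-N(t'))\Big|\le C_0\,(L|t-t'|)^{1/2}\|\nabla\varphi\|_\infty . \tag{8}
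$$

Third, on $[0,T]\times(\mathbb R^3\setminus\{0\})$ we have $N\in L^2_{\rm loc}$ and

$$
\partial_tN+\operatorname{div}(Nv)=\theta\Delta N,\qquad v=E[N]-E[Q_\theta]. \tag{9}
$$

### 4.1 A local bound

Put $\mathfrak m(x,t)=\int(1+|x-x'|)^{-2}\,N(t,dx')$. It is locally bounded by (8). For $0<r\le1$,

$$
|E[N](x)|\le\int_{|x-x'|<r}|K(x-x')|\,N(dx')+Cr^{-2}\mathfrak m(x). \tag{10}
$$

**Lemma 5.** *Let $\chi\in C_c^\infty(\mathbb R^3\setminus\{0\})$ with $0\le\chi\le1$. Suppose that $\Gamma\ge1$ bounds $N(0)$, $Q_\theta$, $|E[Q_\theta]|$ and $\mathfrak m$ on $\operatorname{supp}\chi$ at all times. Then*

$$
\sup_t\int\chi^{15}N^4\le C_\chi\Gamma^4 .
$$

*The constant depends only on $\chi$, so the estimate also applies to the rescalings $N^{(j)}$.*

*Proof.* We use Hedberg's argument [9]. Take $r=\delta\chi(x)$ in (10), with $\delta$ so small that $\chi\ge\chi(x)/2$ on the ball of radius $r$ about $x$. With $\mathcal M$ the maximal operator, we get $\chi^2|E[N]|\le C\delta\,\mathcal M(\chi^3N)+C\delta^{-2}\Gamma$. Optimizing in $\delta$ gives

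$$
\chi^2|E[N]|\le C\,\Gamma^{1/3}\mathcal M(\chi^3N)^{2/3}+C_\chi\Gamma . \tag{11}
$$

In the rest of the proof, local spaces refer to $[0,T]\times(\mathbb R^3\setminus\{0\})$. Since $\operatorname{curl}v=0$ and $\operatorname{div}v=N-Q_\theta\in L^2_{\rm loc}$, we have $v\in L^2H^1_{\rm loc}$. The DiPerna–Lions commutator lemma [7, Lemma II.1] therefore shows that spatial mollifications of $N$ solve (9), with the same $v$, up to an error tending to zero in $L^1_{\rm loc}$. Hence, for convex Lipschitz $\beta\in C^1$,

$$
\partial_t\beta(N)+\operatorname{div}(\beta(N)v)+\big(N\beta'(N)-\beta(N)\big)(N-Q_\theta)\le\theta\Delta\beta(N), \tag{12}
$$

with initial value $\beta(N(0))$.

Suppose that $N\in L_{\rm loc}^{1+2p/3}$ for some $p\ge3/2$. By (11), $v\in L_{\rm loc}^{p+3/2}$, so $N|v|^p\in L^1_{\rm loc}$. Let $\beta(u)=u^p$ for $u\le\lambda$, continued by its tangent line, and put $N_\lambda=\min(N,\lambda)$. Test (12) with $\chi^{2p}$. The good term is $(p-1)N(\chi^2N_\lambda)^p$. The other space-time terms are bounded by

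$$
C'N(\chi^2N_\lambda)^{p-1}(1+|v|)\le\tfrac{p-1}2N(\chi^2N_\lambda)^p+C''N(1+|v|)^p,
$$

with constants independent of $\lambda$. Thus $N\in L^{p+1}_{\rm loc}$. Starting from $p=3/2$ and iterating, we find that $N\in L^p_{\rm loc}$ for every finite $p$. Consequently (12) holds for $\beta=u^p$ with any $p>1$.

Now take $\beta=u^4$. Put $Y=\int\chi^{15}N^4$ and $I=\int(\chi^3N)^5$. By (11), the maximal inequality and Young's inequality,

$$
Y'+3I\le C_\chi\int(\chi^3N)^4\big(\Gamma+\chi^2|E[N]|\big)\le C_\chi\big(\Gamma I^{4/5}+\Gamma^{1/3}I^{14/15}\big)\le2I+C_\chi\Gamma^5 .
$$

Also $\Gamma Y\le I+C_\chi\Gamma^5$. Hence $Y'+\Gamma Y\le C_\chi\Gamma^5$, and $Y(0)\le C_\chi\Gamma^4$. This proves the bound for almost every $t$. Weak continuity extends it to every $t$. ∎

### 4.2 Electrons stay in their stages

**Lemma 6.** *Let $\kappa$ be small and $A$ large. For every frozen solution with $\theta=0$, whatever its constant $C_0$, the measure $N(t)$ is carried by $\bigcup_{j\le k}U_j$. Moreover,*

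$$
N^{(j)}(t)(U_0)=\int\zeta\,dN^{(j)}(t)=\kappa\qquad(j\le k).
$$

*Proof.* Say that stage $j$ *retains its mass* if $\int\zeta\,dN^{(j)}(t)$ is nondecreasing on $[0,T/\ell_j^2]$. Put

$$
m_j=\sup_t\int(1+|y|)^{-2}\,dN^{(j)}(t).
$$

We first show that $m_j\le1$ implies that stage $j$ retains its mass. The function $Q_0$ is invariant under the rescaling. Apply Lemma 5 to $N^{(j)}$, with $\chi$ supported in $9<|y|<20$ and equal to $1$ on $13\le|y|\le16$. Both $Q_0$ and the initial density vanish on $\operatorname{supp}\chi$, and $\mathfrak m\le C$ there. By (7) we may take $\Gamma=A$. So the $L^4$ norm of $N^{(j)}$ on $13\le|y|\le16$ is at most $CA$. Taking $r=A^{-4/9}$ in (10) gives

$$
|E[N^{(j)}]|\le C(r^{1/4}A+r^{-2})\le CA^{8/9}\qquad\text{for }14\le|y|\le15 .
$$

For large $A$, (7) now gives $v\cdot\nabla\zeta\ge0$, as required.

Next let $j\to-\infty$. By (8), $N^{(j)}(t)-N^{(j)}(0)$ tends to zero in distributions, uniformly in $t$, and the tails of the integral defining $m_j$ are uniformly small. At $t=0$ that integral is at most $C\kappa$. So all sufficiently large stages retain their mass.

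Suppose that all stages $i<j$ retain their mass. Let $\varphi$ be a cutoff equal to $1$ on $B_{2\Lambda}$ and supported in $B_{3\Lambda}$. By (8), $\int\varphi(x/\ell_i)\,d(N(t)-N(0))\to0$ as $i\to-\infty$. Therefore

$$
\sum_{i<j}\big(N(t)(U_i)-N(0)(U_i)\big)+N(t)\Big(\mathbb R^3\setminus\bigcup_{i<j}U_i\Big)\le\sum_{i\ge j}\kappa\ell_i\le2\kappa\ell_j, \tag{13}
$$

where all terms on the left are nonnegative. With (4), this gives $m_j\le C\kappa\le1$.

By induction, every stage retains its mass. Letting $j\to\infty$ in (13) finishes the proof. ∎

### 4.3 One stage switches the next

**Proposition 7.** *The parameters $\Lambda,M,\kappa,A$ can be chosen so that the following holds. Let $N$ be a frozen solution with $\theta=0$ and datum $N_0^{k,\sigma}$. Assume that*

$$
k=0,\quad\text{or}\quad k\ge1\text{ and stage }1\text{ is in state }\sigma. \tag{H}
$$

*Then $|X_0(t)-\sigma e_1|\le\gamma/2$ for $T_0\le t\le T$.*

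*Proof.* **Step 1: trajectories.** By Lemma 6, $\varrho=N\mathbf 1_{U_0}$ is a compactly supported solution of the continuity equation with velocity $v$. Inequality (12) gives

$$
\frac d{dt}\int\varrho^p\le(p-1)\int q\varrho^p\qquad(1<p<\infty). \tag{14}
$$

Letting $p\to\infty$ shows that $\varrho$ is bounded. So $v$ is bounded and log-Lipschitz near $\overline{U_0}$, and its trajectories $Y(t,y)$ are unique and continuous in $(t,y)$. By the superposition principle [2, Theorem 8.2.1], $\varrho(t)$ is the push-forward of $n^k$ under $Y(t,\cdot)$. The same holds in every stage.

By (4) and Lemma 6, the other stages contribute at most $C\kappa$ to $E[N]$ on $U_0$. In the box, $q=0$. So while the electrons remain in the box, their density is at most $C\kappa$ and their velocity is $e_1+O(\kappa)$. Consequently, in its own units, every stage moves with speed at most $2$ up to time $1/2$.

**Step 2: the motion to leading order.** Let $\mathcal C_\sigma$ be the union of the box and the teeth of type $\sigma$. Let $t_*\le T$ be maximal such that $\operatorname{supp}\varrho(t)\subset\mathcal C_\sigma$ for $t\le t_*$. We work on $[0,t_*]$.

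By (6) and (14), $\varrho\le C_M\kappa$. Hence $|E[N]|\le C_M\kappa$ on $U_0$. On $\mathcal C_\sigma$ we have $-\nabla\Psi=-f_\sigma'(y_1)e_1+O_M(\kappa)$. If $\bar Y$ is the flow of $-f_\sigma'(y_1)e_1$, Gronwall's lemma gives

$$
Y(t,y)=\bar Y(t,y)+O_M(\kappa)\qquad(y\in\operatorname{supp}n^k). \tag{15}
$$

Let $\bar a(t)$ be the push-forward of $a$ under $\bar Y(t,\cdot)$. The functions $\varrho(t)/\kappa-\bar a(t)$ are uniformly bounded and supported in $U_0$. They tend to zero against Lipschitz test functions as $\kappa\to0$. Cutting off $K$ near its singularity, we obtain

$$
E[\varrho(t)]=\kappa E[\bar a(t)]+o(\kappa)\quad\text{uniformly}. \tag{16}
$$

The function $\bar a$ does not depend on $M$. So for small $\kappa$ the bound on the field improves to

$$
|E[N]|\le C_*\kappa\ \text{ on }U_0,\qquad\text{where }C_*\text{ depends only on }\Lambda. \tag{17}
$$

Fix $M\ge\max(6,24C_*/s)$.

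**Step 3: the field for $t\le5/4$.** At these times $\bar a(t)=a(\cdot-te_1)$, so (16) produces the first term of $\kappa F^k$. We evaluate the contributions of the other stages on $U_0$.

A stage $j<0$ has mass $\kappa\ell_j$. By Step 1, its electrons have moved a distance at most $C/\ell_j$. By (4), its field differs from the initial one by at most $C\kappa(\Lambda\ell_j)^{-3}$. These stages therefore contribute

$$
\kappa\sum_{j<0}E[S_ja]+O(\kappa\Lambda^{-6})+o(\kappa).
$$

A stage $j$ with $2\le j\le k$ contributes $\kappa\ell_jK(x-\ell_jx_*)+O(\kappa\ell_j^2\Lambda^{-3})$. These errors sum to $O(\kappa\Lambda^{-7})$.

If $k\ge1$, Taylor expansion shows that stage $1$ contributes

$$
\kappa\ell_1K(x-\ell_1x_*)-\kappa\Lambda^{-2}DK(x_*)X_1(\Lambda^2t)+O(\kappa\Lambda^{-6}).
$$

From $DK(x)=(\mathrm{Id}-3x\otimes x/|x|^2)/(4\pi|x|^3)$ we get

$$
-\Lambda^{-2}\,e_3\cdot DK(x_*)X=s\,X\cdot(e_1+\tfrac13e_3).
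$$

Altogether,

$$
E[N]_3=\kappa F_3^k+h\,d(t)+O(h/\Lambda)+o(h), \tag{18}
$$

where $d=0$ if $k=0$, and $d(t)=X_1(\Lambda^2t)\cdot(e_1+\frac13e_3)$ if $k\ge1$. In the second case $|d|\le20$, and (H) gives $|d(t)-\sigma|\le2\gamma$ for $t\ge T_0\Lambda^{-2}$.

**Step 4: entering the teeth.** Fix $y\in\operatorname{supp}n^k$. Suppose that its trajectory reaches the plane $y_1=-2$ by time $t_*$. By (15), it does so at time $\tau(y)+O_M(\kappa)$. Until then $\dot Y_3=E[N]_3+O(\kappa^2)$. Integrate (18) and use the definition of $Z^k$. In both cases $k=0$ and $k\ge1$, we find at the crossing time

$$
|Y_3-y_3-\kappa Z^k(y)-\sigma h|\le\big(4\gamma+C/\Lambda+o(1)\big)h .
$$

By (5), $y_3+\kappa Z^k(y)$ lies within $\gamma h$ of $4h\mathbb Z$. So, for $\Lambda$ larger than an absolute constant and $\kappa$ small,

$$
|Y_3-mh|\le h/4\qquad\text{for some }m\equiv\sigma\pmod4 .
$$

Thus the trajectory enters a tooth of type $\sigma$, well away from its walls.

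Afterwards $w=Y_3-mh$ satisfies

$$
|\dot w+g(Y_1)w|\le2C_*\kappa
$$

by (6) and (17). By (15), we have $g(Y_1)\ge M$ once a further time $3/M$ has passed. Therefore, up to time $t_*$,

$$
|w|\le h/4+6C_*\kappa/M\le h/2 .
$$

Together with (15), this places the compact set $\operatorname{supp}\varrho(t_*)$ in the interior of $\mathcal C_\sigma$. Hence $t_*=T$.

Finally, $X_0(t)=\int\bar Y(t,y)a(y)\,dy+o(1)$. For $t\ge T_0$ the integral is within $\gamma/4$ of $\sigma e_1$, by the choice of $T_0$ and the symmetry of $a$. None of the conditions imposed on $\Lambda$, $M$ and $\kappa$ involves $A$, so $A$ can be chosen last. ∎

From now on $\Lambda,M,\kappa,A$ are fixed.

**Corollary 8.** *For every $C_0$ there is $\theta\in(0,1]$ with the following property. Every frozen solution at temperature $\theta$ with constant $C_0$ that satisfies (H) has $|X_0(t)-\sigma e_1|\le\frac34\gamma$ for $T_0\le t\le T$.*

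*Proof.* Otherwise there are counterexamples $N_\nu$ with $\theta_\nu\to0$. We may assume that $\sigma$ is fixed and that $k_\nu$ is constant or tends to infinity. By (8), a subsequence converges weakly as measures, uniformly in $t$.

Lemma 5 bounds this subsequence in $L^\infty L^4_{\rm loc}$ away from the origin. Hence $E[N_\nu]$ converges locally uniformly there: the singular part of the kernel is controlled by the $L^4$ bound, and its tail by (8). So the limit is a frozen solution with $\theta=0$. The barycentres converge uniformly, and condition (H) is closed. This contradicts Proposition 7. ∎

## 5. The full system

For $0<\theta\le1$, replace $(c,V)(x,t)$ by $\theta\,(c,V)(x,\theta t)$. This change of variables turns (1) into

$$
\partial_tc_i=D_i\operatorname{div}(\theta\nabla c_i+z_ic_i\nabla V),\qquad-\Delta V=\sum_iz_ic_i. \tag{19}
$$

The background state becomes $\theta c^*$. The definition of an energy solution keeps its form, with

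$$
\xi_i=2\theta\nabla\sqrt{c_i}+z_i\sqrt{c_i}\nabla V,\qquad\mathcal F=\theta\sum_i\int H(c_i|\theta c_i^*)+\frac12\int|\nabla V|^2 .
$$

It suffices to prove non-uniqueness for (19) with one value of $\theta$.

In this section, constants may depend on the fixed parameters, on $\Omega$ and on $c^*$. They do not depend on $\theta,\varepsilon\in(0,1]$, on $k$ or on $\sigma$. In setting (B), omit $P$ throughout.

### 5.1 The initial data

Choose $r_0\le1$ with $\overline{B_{3r_0}}\subset\Omega$, and a cutoff $\eta\in C_c^\infty(B_{2r_0})$ equal to $1$ on $B_{r_0}$. Define $W$ by $\nabla W=E[N_0^{k,\sigma}-Q_0]$ and $W(e_1)=0$. Both densities are bounded by $C|x|^{-2}$, so $|\nabla W|\le C/|x|$.

The function $\rho=2\nabla\eta\cdot\nabla W+W\Delta\eta$ is smooth, and bounded in $C^1$ uniformly in $k$ and $\sigma$. Fix $\rho_0\in C_c^\infty(B_{3r_0})$ with $\rho_0\ge|\rho|$ for all $k$ and $\sigma$. Define the datum $c^{k,\sigma}$ by

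$$
\begin{aligned}
N^{\rm in}&=\theta N^*+\eta\,(N_0^{k,\sigma}+\theta|x|^{-2})+\rho_0+\rho,\\
Q^{\rm in}&=\theta Q^*+\eta\,(Q_0+\theta|x|^{-2})+\rho_0,\qquad P^{\rm in}=\theta P^* .
\end{aligned}
$$

Its potential is the compactly supported function $V^{\rm in}=\eta W$. In particular, the total charge vanishes. Also

$$
\theta c_i^*\le c_i^{\rm in}\le C|x|^{-2},\qquad|\nabla V^{\rm in}|+\theta|\nabla\log c_i^{\rm in}|\le C/|x| . \tag{20}
$$

For the last bound, note that on $B_{r_0}$ the functions $N^{\rm in}$ and $Q^{\rm in}$ are at least $\theta|x|^{-2}$ and have gradients at most $C|x|^{-3}$.

By dominated convergence, $c^{k,\sigma}\to c^\infty$ in $L^{6/5}$ as $k\to\infty$. The limit $c^\infty$ does not depend on $\sigma$.

### 5.2 Scale-invariant bounds

The global energy inequality controls every energy solution at every small scale.

**Lemma 9.** *Every energy solution of (19) with datum $c^{k,\sigma}$ satisfies, for $0<\ell\le r_0/2$,*

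$$
\sup_{t\le\ell^2}\int_{B_\ell}\Big(\sum_ic_i\big(1+\theta\log^+(\ell^2c_i)\big)+|\nabla V|^2\Big)+\int_0^{\ell^2}\mathcal D\le C\ell .
$$

*Proof.* Let $\eta_\ell$ be a standard cutoff equal to $1$ on $B_\ell$ and supported in $B_{2\ell}$. For a function $f$, put $f^\ell=(1-\eta_\ell)f+\eta_\ell f(\ell e_1)$. If $|\nabla f|\le C/|x|$, then $|\nabla f^\ell|\le C/(|x|+\ell)$, and $|f-f^\ell|\le C(1+|\log(|x|/\ell)|)$ on $B_{2\ell}$.

Define $\bar V=(V^{\rm in})^\ell$ and $\theta\log\bar c_i=(\theta\log c_i^{\rm in})^\ell$, and set

$$
\mathcal H(t)=\theta\sum_i\int H(c_i|\bar c_i)+\frac12\int|\nabla(V-\bar V)|^2 .
$$

By (20), $\bar c_i\le C\ell^{-2}$ on $B_{2\ell}$ and $\mathcal H(0)\le C\ell$. The Poisson equation gives

$$
\mathcal H(t)=\mathcal F(t)-\sum_i\int c_i(t)\bar\mu_i+\text{const},\qquad\bar\mu_i=\theta\log\frac{\bar c_i}{\theta c_i^*}+z_i\bar V\in C_c^\infty(B_{3r_0}).
$$

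Let $w$ be $(|x|^2+\ell^2)^{-1/2}$ multiplied by a fixed cutoff in $C_c^\infty(\Omega)$ that equals $1$ on $B_{3r_0}$. Then $|\nabla\bar\mu_i|+\ell^2|\nabla(w^2)|\le Cw$. Put $m(t)=\ell^2\sum_i\int c_iw^2$, so that $m(0)\le C\ell$.

Test the continuity equations with $\ell^2w^2-\bar\mu_i$ and add the energy inequality:

$$
\mathcal H(t)+m(t)+\frac12\int_0^t\mathcal D\le C\ell+\frac C\ell\int_0^t\sqrt{m\,\mathcal D}.
$$

Young's inequality and Gronwall's lemma bound the left side by $C\ell$ for $t\le\ell^2$. On $B_\ell$ we have $\nabla\bar V=0$ and $c_i\log^+(\ell^2c_i)\le H(c_i|\bar c_i)+Cc_i$. The claim follows. ∎

### 5.3 The limit of slow ions

**Lemma 10.** *There is $C_0$, independent of $\theta$, with the following property. Fix $\theta\in(0,1]$ and $\sigma$. Consider energy solutions with $\varepsilon_\nu\to0$ and data $c^{k_\nu,\sigma}$. Let $j_\nu\to\infty$ and $k_\nu-j_\nu\to k\in\{0,1,\dots,\infty\}$. Then a subsequence of $N_\nu^{(j_\nu)}$ converges weakly, uniformly on $[0,T]$, to a frozen solution at temperature $\theta$ with constant $C_0$ and datum $N_0^{k,\sigma}+\theta|x|^{-2}$.*

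*Proof.* Rescale all the densities and the potential by $\ell_{j_\nu}$. This leaves (19) invariant. For each $L\ge1$ and all large $\nu$, Lemma 9 gives

$$
\sup_{t\le T}\int_{B_L}\Big(\sum_ic_i+|\nabla V|^2\Big)\le CL,\qquad\int_0^T\mathcal D\le C,
$$

together with local equi-integrability of the densities. By Cauchy–Schwarz, for $\varphi\in C_c^\infty(B_L)$,

$$
\Big|\int\varphi\,(c_i(t)-c_i(t'))\Big|\le C\,(D_iL|t-t'|)^{1/2}\|\nabla\varphi\|_\infty . \tag{21}
$$

So a subsequence converges weakly, uniformly in time. The limit satisfies (8) with a constant $C_0$ independent of $\theta$.

The rescaled initial densities $N$, $P$, $Q$ converge in $L^1_{\rm loc}$ to $N_0^{k,\sigma}+\theta|x|^{-2}$, $0$ and $Q_\theta$, respectively. Since $\varepsilon_\nu\to0$, (21) shows that $Q(t)=Q_\theta$ in the limit. Applying (21) to the limit of $P$, with cutoffs of radius $L\to\infty$, gives $P(t)=0$.

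As in Lemma 3, $\sqrt{N_\nu}$ converges strongly in $L^2_{\rm loc}$. Let $v$ and $\xi$ be the weak limits of $\nabla V_\nu$ and of the electron fields $\xi_\nu$. Then

$$
\partial_tN=\operatorname{div}(\sqrt N\xi),\quad\xi=2\theta\nabla\sqrt N-\sqrt Nv,\quad\operatorname{div}v=N-Q_\theta,\quad\operatorname{curl}v=0 .
$$

The field $v-E[N-Q_\theta]$ is harmonic on $\mathbb R^3$. The average of its modulus over $B_L$ is $O(1/L)$, so it vanishes.

It remains to show that $N\in L^2_{\rm loc}$ away from the origin. The truncation $N_\lambda=\min(N,\lambda)$ satisfies

$$
\theta\nabla N_\lambda=\mathbf 1_{\{N<\lambda\}}(\sqrt N\xi+Nv). \tag{22}
$$

Hence $N_\lambda\in L^2H^1_{\rm loc}$ and $-v\cdot\nabla N_\lambda\le|\xi|^2/(4\theta)$. Test $\operatorname{div}v=N-Q_\theta$ with $\chi^2N_\lambda$, where $0\le\chi\in C_c^\infty(\mathbb R^3\setminus\{0\})$:

$$
\int\chi^2N_\lambda^2\le\frac1{4\theta}\int\chi^2|\xi|^2+\int\chi N_\lambda\big(\chi Q_\theta+2|v||\nabla\chi|\big).
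$$

Use Young's inequality, integrate in time, and let $\lambda\to\infty$. This gives $N\in L^2_{\rm loc}$. Then $Nv\in L^1_{\rm loc}$, and (22) yields $\sqrt N\xi=\theta\nabla N-Nv$. This is (9). ∎

### 5.4 Proof of Theorem 1

Take $C_0$ from Lemma 10, and then $\theta$ from Corollary 8.

**Claim.** There are $\varepsilon_0>0$ and $j_0$ such that the following holds for $\varepsilon\le\varepsilon_0$, for $j_0\le j\le k<\infty$, and for every energy solution with datum $c^{k,\sigma}$. If $j=k$, or if stage $j+1$ is in state $\sigma$, then stage $j$ is in state $\sigma$.

Suppose not. Then there are counterexamples with $\varepsilon_\nu\to0$ and $j_\nu\to\infty$. Along a subsequence, $\sigma$ is fixed and $k_\nu-j_\nu$ is constant or tends to infinity. By Lemma 10, the rescaled electron densities converge to a frozen solution, and the barycentres converge uniformly. The limit satisfies (H), and $|X_0(t)-\sigma e_1|\ge\gamma$ for some $t\in[T_0,T]$. This contradicts Corollary 8 and proves the claim.

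**Two solutions.** Fix $\varepsilon\le\varepsilon_0$. For each finite $k\ge j_0$ and each $\sigma$, Lemma 3 provides an energy solution with datum $c^{k,\sigma}$. By the claim and downward induction from $j=k$, all its stages $j_0\le j\le k$ are in state $\sigma$.

Let $k\to\infty$ and apply Lemma 3 again. We obtain energy solutions $c^+$ and $c^-$ with the same datum $c^\infty$ and

$$
|X_j^\pm(T)\mp e_1|\le\gamma\qquad\text{for all }j\ge j_0 .
$$

Their electron densities differ at each of the times $T\ell_j^2$, and these times tend to zero. Undoing the change of variables gives the first assertion, with $c^{\rm in}=c^\infty/\theta$.

**A continuum in setting (B).** Choose $t_1>0$ and a smooth function $\varphi$ such that $\Phi(c)=\int\varphi N(t_1)$ satisfies $\Phi(c^-)<\Phi(c^+)$. Fix any number $\phi$ strictly between these two values.

For $\tau>0$ and $\lambda\in[0,1]$, consider the smooth datum $(1-\lambda)c^-(\tau)+\lambda c^+(\tau)$. Its energy solution is unique by Theorem 2(c). By Lemma 3, the value of $\Phi$ on this solution is therefore continuous in $\lambda$. For $\lambda=0,1$ the solutions are time translates of $c^-$ and $c^+$. So for small $\tau$ there is $\lambda_\tau$ for which $\Phi=\phi$.

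By Theorem 2(b), these data converge to $c^{\rm in}$ in $L^{6/5}$ as $\tau\to0$. Lemma 3 gives an energy solution with datum $c^{\rm in}$ and $\Phi=\phi$. Different values of $\phi$ give different solutions. ∎
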